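\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\Ex}{\operatorname{Exc}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Plateau's laws with unequal surface tensions]{Plateau's laws for minimal partitions\\ with unequal surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the regularity of minimal partitions whose surface tensions are the edge lengths of a Euclidean simplex. This includes all systems of three immiscible fluids satisfying the strict triangle inequality, and any number of fluids with nearly equal tensions. We prove that Plateau's laws hold everywhere in $\R^3$, and outside a closed set of codimension four in $\R^n$. We also prove $C^{1,\kappa}$ regularity near simplicial junctions of every codimension. The results apply to minimal clusters in Grushin spaces, up to the singular hyperplane.
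\end{abstract}

\maketitle

\section{Introduction}

In a minimal partition problem one divides a region into chambers so that the interfaces cost as little as possible. Let $I=\{0,\dots,k\}$ and $n\ge2$. A \emph{partition} of an open set $U\subset\R^n$ is a family $E=(E_i)_{i\in I}$ of disjoint sets of locally finite perimeter covering $U$ up to a null set. Given \emph{surface tensions} $\sigma_{ij}=\sigma_{ji}>0$, its perimeter in a Borel set $A$ is
\begin{equation}\label{eq:P}
P_\sigma(E;A)=\sum_{i<j}\sigma_{ij}\,\Hn(\Sigma_{ij}\cap A),\qquad \Sigma_{ij}=\partial^*E_i\cap\partial^*E_j .
\end{equation}
Equal tensions describe soap bubble clusters \cite{Alm,Mag}, and unequal ones describe immiscible fluids \cite{Whi}.

For equal tensions, Taylor \cite{Tay} proved \emph{Plateau's laws} in $\R^3$: interfaces meet in threes along curves, and the curves meet in fours at points. Simon \cite{Sim} and Colombo, Edelen and Spolaor \cite{CES} obtained regularity near these two junctions in $\R^n$. Junctions of higher codimension occur already in standard bubbles, whose minimality has recently been established \cite{MN1,MN2,Sul,LG}.

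For unequal tensions, existence and almost everywhere regularity are known \cite{Whi,Leo}, as is the planar theory \cite{Mor}. We know of no published proof of the analogue of Taylor's theorem. Her classification of singularities goes through a finite list of geodesic nets with angles of $120^\circ$, and this list is no longer available.

Our starting point is the study of regular minimal partitions in the Grushin plane, begun by Franceschi \cite{Fra} and continued in \cite{FS,FPS}. A change of variables turns such a partition into an almost minimizer of \eqref{eq:P}, so we work in that class. Given $\Lambda\ge0$ and $\beta>0$, we call $E$ a \emph{$(\Lambda,\beta)$-minimizer} in $U$ if
\[
P_\sigma(E;B_r(x))\le P_\sigma(E';B_r(x))+\Lambda r^{n-1+\beta}
\]
whenever $E'$ agrees with $E$ outside a compact subset of $B_r(x)\Subset U$. If $\Lambda=0$, we call $E$ \emph{minimizing}.

Throughout the paper the tensions are \emph{simplicial}. This means that
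\begin{equation}\label{eq:simp}
\sigma_{ij}=|a_i-a_j|\quad\text{for some affinely independent points }a_0,\dots,a_k\in\R^k .
\end{equation}
For three chambers, \eqref{eq:simp} is the strict triangle inequality. For any number of chambers, it holds for equal tensions and for all nearby ones.

Let $\emptyset\ne J\subset I$, and let $\ell_i$, $i\in J$, be affine functions on $\R^n$ with $|\nabla\ell_i-\nabla\ell_j|=\sigma_{ij}$. They define the \emph{standard partition}
\[
C_i=\{\ell_i>\ell_j\text{ for all }j\in J\setminus\{i\}\}\quad(i\in J),\qquad C_i=\emptyset\quad(i\notin J).
\]
If the $\ell_i$ are linear, we call $C$ a \emph{standard cone}. For $|J|=2,3,4$ it is a hyperplane, a triple junction with Young's angles, and a tetrahedral junction. Standard partitions are minimizing \cite{LM}.

\begin{thm}\label{thm:main}
Let $\sigma$ be simplicial and let $E$ be a $(\Lambda,\beta)$-minimizer in $U\subset\R^n$. There are $\kappa=\kappa(n,\sigma,\beta)>0$ and a relatively closed set $Z\subset U$ with the following properties.
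\begin{enumerate}
\item $Z$ is empty if $n\le3$, is discrete if $n=4$, and has Hausdorff dimension at most $n-4$ if $n\geq5$.
\item Near each $x\in U\setminus Z$ there is a $C^{1,\kappa}$ diffeomorphism $\Phi$, with $\Phi(x)=0$ and $D\Phi(x)=\mathrm{Id}$, that maps $E$ to a standard cone up to null sets.
\end{enumerate}
\end{thm}

The bound $n-4$ is sharp, by Brakke's minimizing cone over the hypercube \cite{Bra}. Theorem \ref{thm:main} follows from the next two results. We write $\chi_E=(\chi_{E_i})_{i\in I}$.

\begin{thm}\label{thm:eps}
There are $\eps_0,\kappa,K>0$, depending on $n,\sigma,\beta$, with the following property. Let $E$ be a $(\Lambda,\beta)$-minimizer in $B_3$, and let $C$ be the standard partition defined by $(\ell_i)_{i\in J}$. Suppose that
\[
\eps:=\|\chi_E-\chi_C\|_{L^1(B_2)}+\sqrt\Lambda\le\eps_0 .
\]
Then there are functions $u_i$, $i\in J$, with $\|u_i-\ell_i\|_{C^{1,\kappa}(B_{1/2})}\le K\eps$ such that, up to null sets in $B_{1/2}$,
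\[
E_i=\{u_i>u_j\text{ for all }j\in J\setminus\{i\}\}\quad(i\in J),\qquad E_i=\emptyset\quad(i\notin J).
\]
Moreover, every blow-up of $E$ at a point of $B_{1/2}$ is a standard cone.
\end{thm}

Any number $|J|\le n+1$ of chambers may meet here. For $|J|\ge5$ the statement goes beyond \cite{Tay,Sim,CES} even when the tensions are equal.

\begin{thm}\label{thm:cones}
If $\sigma$ is simplicial, every minimizing cone in $\R^2$ or $\R^3$ is a standard cone.
\end{thm}

Some hypothesis on $\sigma$ is needed. If $a_0,\dots,a_3$ are the vertices of a square, the four quadrants form a minimizing cone, by the calibration of \cite{LM}. We do not treat tensions that are not simplicial.

Now let $\alpha\ge0$, and let $P_\alpha$ be the Grushin perimeter on $\R\times\R^{n-1}$ defined by the vector fields $\partial_x$ and $|x|^\alpha\partial_{y_j}$. A \emph{minimal cluster} is a partition minimizing
\[
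\frac12\sum_{i<j}\sigma_{ij}\big(P_\alpha(E_i)+P_\alpha(E_j)-P_\alpha(E_i\cup E_j)\big)
\]
with prescribed finite, positive Lebesgue measures of $E_1,\dots,E_k$. For $\alpha=0$ this is the Euclidean problem. Let $\Psi(x,y)=(\operatorname{sgn}(x)|x|^{\alpha+1}/(\alpha+1),\,y)$.

\begin{cor}\label{cor:grushin}
If $\sigma$ is simplicial and $E$ is a minimal cluster, then $\Psi(E)$ satisfies the conclusions of Theorem \ref{thm:main} in all of $\R^n$, including the hyperplane $\{x=0\}$.
\end{cor}

For equal tensions in the plane, this is the Steiner property of \cite{FPS}.

The proof of Theorem \ref{thm:eps} follows De Giorgi's excess decay scheme. The excess is the defect in the paired calibration of Lawlor and Morgan \cite{LM}; such defects are used as relative energies in \cite{FHLS}. Since it vanishes on all translates of a standard cone, junctions of all codimensions can be treated together. The new ingredients are a height estimate valid for arbitrary partitions, and an interpolation, in the spirit of Luckhaus \cite{Luc}, performed on the functions $\ell_i$.

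For Theorem \ref{thm:cones} we open the vertex of a cone by a Gaussian displacement of its chambers, which avoids any list of nets. The interpolation of Gram matrices used there comes from Milman and Neeman \cite{MN2}. The spectral gap of Section \ref{S:lin} is closely related to the stability theorem of Milman and Xu \cite{MX} and, for equal tensions and at most four chambers, to \cite{Sim,CES}. We prove the form that we need, and claim no novelty for it or for the Gaussian inequality that it implies.

\medskip
The paper is organized as follows. Section \ref{S:exc} contains the height and Caccioppoli estimates. In Section \ref{S:lin} we study the linearized problem, and in Section \ref{S:reg} we prove Theorem \ref{thm:eps}. The remaining results are proved in Section \ref{S:cones}. Appendix \ref{app} recalls standard facts on blow-ups and volume constraints.

\section{Estimates for the excess}\label{S:exc}

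In Sections \ref{S:exc}--\ref{S:reg} we assume $n\ge\max\{k,3\}$. This restriction is removed at the end of Section \ref{S:reg}. Positive constants $c,K$ depend only on $n,\sigma$ and, in Section \ref{S:reg}, on $\beta$.

A \emph{frame} is a family $a=(a_i)_{i\in I}$ in $\R^n$ with $a_0=0$ and $|a_i-a_j|=\sigma_{ij}$. We write $a_{ij}=a_i-a_j$, and likewise for other quantities indexed by $I$. We set $e_{ij}=a_{ij}/\sigma_{ij}$. For $h\in\R^I$, the \emph{fan} $C(a,h)$ is the standard partition defined by $\ell_i=a_i\cdot x+h_i$, $i\in I$. Its \emph{walls} $W_{ij}$ and \emph{edges} $W_{ijl}$ are the sets where exactly two, respectively three, of the functions attain the maximum.

By affine independence there are vectors $\xi_i$ with $a_{ij}\cdot\xi_i=1$ for all $j\neq i$. Moving along $\xi_i$ or $\xi_i+\xi_j$ gives the following facts.
\begin{itemize}
\item[(F1)] If $x\in\overline{C_i}$, then $C_i\cap B_r(x)$ contains a ball of radius $cr$.
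\item[(F2)] If $x\in\overline{C_i}\cap\overline{C_j}$, then $B_r(x)$ contains a ball of radius $cr$, centered on $W_{ij}$, that meets no other chamber.
\item[(F3)] If $C_i\cap B_r(x)=\emptyset$, then $\ell_i(x)\le\max_j\ell_j(x)-cr$.
\end{itemize}

Let $E$ be a partition, and let $\nu_{ij}$ be the unit normal to $\Sigma_{ij}$ pointing into $E_i$. The map $F=\sum_i a_i\chi_{E_i}$ determines $\chi_E$ by an affine formula, and
\[
DF=\sum_{i<j}a_{ij}\otimes\nu_{ij}\,\Hn\llcorner\Sigma_{ij}.
\]
We write $\curl F=DF-DF^T$. The \emph{excess} is the measure
\begin{equation}\label{eq:exc}
\Ex_a(E;A)=P_\sigma(E;A)-\dv F(A)=\frac12\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}\cap A}|\nu_{ij}-e_{ij}|^2\,d\Hn .
\end{equation}
A compactly supported change of $E$ changes perimeter and excess by the same amount. For $0\le\zeta\in C^1_c$ and $b\in\R^n$ we have
\begin{equation}\label{eq:perb}
\int\zeta\,dP_\sigma\le\int\zeta\,d\Ex_a+\int|F-b|\,|\nabla\zeta| .
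\end{equation}
If the excess vanishes in a ball, then $DF$ is symmetric and nonnegative there. So $F$ is the gradient of a convex function, and $E$ agrees with a fan in that ball.

We use the weak norm
\[
\|w\|_{x,r}=\sup\Big\{r^{-n}\Big|\int w\,\zeta\Big|:\zeta\in C^1_c(B_r(x)),\ |\nabla\zeta|\le1/r\Big\}\le r^{-n}\|w\|_{L^1(B_r(x))}.
\]

\begin{lem}[Close fans]\label{lem:fans}
Let $C,C'$ be fans, possibly with different frames, defined by $\ell,\ell'$. Suppose that $\eta=\|\chi_C-\chi_{C'}\|_{0,4}\le c$, and let $J=\{i:C_i\cap B_3\ne\emptyset\}$. Then $|\ell_{ij}-\ell'_{ij}|\le K\eta$ on $B_4$ for $i,j\in J$, and $C'_i\cap B_2=\emptyset$ for $i\notin J$.
\end{lem}

\begin{proof}
The second claim follows from (F1), by testing with a bump function.

Let $W_{ij}$ meet $B_3$. By (F2), a ball of fixed radius in $B_4$, centered on $W_{ij}$, meets only $C_i$ and $C_j$. By (F1), the concentric ball of half the radius meets only $C'_i$ and $C_j'$. In it we are comparing the half-spaces $\{\ell_{ij}>0\}$ and $\{\ell'_{ij}>0\}$. The integrals of a radial bump function and of its gradient over a half-space determine its position and its normal, with Lipschitz dependence near the centered position. Hence $|\ell_{ij}-\ell_{ij}'|\le K\eta$. Any two labels in $J$ are joined by a chain of such walls.
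\end{proof}

We also use the homotopy operator of \cite[Section 4]{IL}, whose kernel is $O(|x-y|^{1-n})$. If a vector field $\mu$ and its curl are finite measures on a ball $B$, it gives $\varphi\in BV(B)$ such that
\begin{equation}\label{eq:hom}
D\varphi-\mu\in L^1(B),\qquad\|D\varphi-\mu\|_{L^1(B)}\le K_B\,|\curl\mu|(B).
\end{equation}

\begin{lem}[Height estimate]\label{lem:height}
For every partition $E$ of $B_2$ and every frame $a$, there is $h$ such that
\[
\|\chi_E-\chi_{C(a,h)}\|_{L^1(B_1)}\le K\Ex_a(E;B_2)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\eta^2=\Ex_a(E;B_2)$ and $B=B_{3/2}$. We may assume $\eta\le1$. By \eqref{eq:perb} the perimeter in $B$ is bounded, so $|\curl F|(B)\le K\eta$.

\smallskip\noindent\textit{Step 1. (Separating two chambers).}
We claim that
\begin{equation}\label{eq:pairs}
\big|\{(x,x')\in(E_i\cap B)\times(E_j\cap B):a_{ij}\cdot(x-x')<0\}\big|\le K\eta^2 .
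\end{equation}
On almost every line with direction $\xi\in\Sp^{n-1}$, the function $F\cdot\xi$ is a step function. If the line contains a pair as in \eqref{eq:pairs}, this function has a negative jump in $B$. Such a jump occurs at a point of an interface where $(e\cdot\xi)(\nu\cdot\xi)<0$, and this forces $|\nu\cdot\xi|\le|\nu-e|$. By the slicing formula for $BV$ functions \cite[Section 3.11]{AFP}, the measure of these lines is at most
\[
K\sum\int_{\Sigma_{lm}\cap B}\int_{\{|\nu\cdot\xi|\le|\nu-e|\}}|\nu\cdot\xi|\,d\xi\,d\Hn\le K\eta^2 .
\]
Writing $x-x'$ in polar coordinates gives \eqref{eq:pairs}.

Choose bounded numbers $c_{ij}=-c_{ji}$ such that $E_i\cap B\cap\{a_{ij}\cdot x<c_{ij}\}$ and $E_j\cap B\cap\{a_{ij}\cdot x>c_{ij}\}$ have equal measure. By \eqref{eq:pairs} this measure is at most $K\eta$. The convex sets
\[
Q_i=\{x\in B:a_{ij}\cdot x>c_{ij}\text{ for all }j\ne i\}
\]
are disjoint. Therefore
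\begin{equation}\label{eq:Q}
|(E_i\cap B)\triangle Q_i|\le K\eta .
\end{equation}
Each $Q_i$ is the intersection of $B$ with a translate of a fixed open cone.

\smallskip\noindent\textit{Step 2. (Matching the hyperplanes).}
Suppose that the lemma fails along a sequence $E^m$. Then $\eta_m\to0$, and we may assume $c_{ij}^m\to c_{ij}$. The limit partition $(Q_i)$ has zero excess, by lower semicontinuity, so it is a fan $C$ in $B$. Let $J=\{i:Q_i\neq\emptyset\}$. Call $i,j\in J$ \emph{adjacent} if the wall $W_{ij}$ of $C$ meets $B$.

Take $\varphi_m$ from \eqref{eq:hom}, applied to $F_m$. By \eqref{eq:Q} and the Poincar\'e inequality on convex sets, for $i\in J$ there are numbers $h_i^m$ with
\[
\|\varphi_m-a_i\cdot x-h_i^m\|_{W^{1,1}(Q_i^m)}\le K'\eta_m .
\]
Here and below $K'$ is independent of $m$.

Let $i,j$ be adjacent and $z\in W_{ij}\cap B$. For $l\ne i,j$, the hyperplane $\{a_{il}\cdot x=c_{il}\}$ is not parallel to $W_{ij}$ and does not cut $Q_i$. So it misses $z$, and the same holds with $j$ in place of $i$. For large $m$, a fixed ball around $z$ is therefore divided between $Q_i^m$ and $Q_j^m$ by the hyperplane $\{a_{ij}\cdot x=c_{ij}^m\}$. Comparing the two traces of $\varphi_m$ on this hyperplane gives
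\begin{equation}\label{eq:ch}
|c_{ij}^m+h_{ij}^m|\le K'\eta_m .
\end{equation}
For $i\notin J$, take $h_i^m$ so negative that the $i$-th chamber of $C^m=C(a,h^m)$ misses $B$. The adjacency graph is connected, so $C^m\to C$ in $B$.

\smallskip\noindent\textit{Step 3. (Conclusion).}
Fix $i\in J$ and $y\in Q_i$. If $x\in B_1\setminus\overline{C_i^m}$, the segment from $y$ to $x$ leaves $C_i^m$ at a point of some $\overline{C_j^m}$, and then $a_{ij}\cdot x+h_{ij}^m<0$. These segments stay in a compact subset of $B$. So, by (F2), $j$ is adjacent to $i$ when $m$ is large. Now \eqref{eq:Q} and \eqref{eq:ch} give $|E_i^m\cap B_1\setminus C_i^m|\le K'\eta_m$.

If $i\notin J$, then $|Q_i^m|\to0$. By the last sentence of Step 1, $Q_i^m$ misses $B_1$ for large $m$, so $|E_i^m\cap B_1|\le K\eta_m$. Summing over $i$ contradicts the choice of the sequence.
\end{proof}

We call $E$ \emph{$\omega$-minimizing} in a ball if it has finite perimeter there and no compactly supported change lowers the perimeter by more than $\omega$.

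\begin{lem}[Caccioppoli inequality]\label{lem:cacc}
If $E$ is $\omega$-minimizing in $B_2$, then for every fan $C=C(a,h)$,
\[
\Ex_a(E;B_1)\le K\big(\|\chi_E-\chi_C\|_{0,2}^2+\omega\big).
\]
\end{lem}

\begin{proof}
Let $\delta=\Ex_a(E;B_2)$ and $H=\|\chi_E-\chi_C\|_{0,2}$. We first prove, for every small $\tau>0$, that
\begin{equation}\label{eq:weakc}
\Ex_a(E;B_1)\le K\tau\delta+K_\tau H^2+\omega .
\end{equation}

\noindent\textit{Step 1. (The competitor).}
Choose $\rho\in(1,3/2)$ so that the shell $\{\rho-140\tau<|x|<\rho\}$ has excess at most $K\tau\delta$. Take Whitney balls $B^v=B_{r_v}(x_v)$, with $r_v=(\rho-|x_v|)/100$, such that the balls $B_{r_v/2}(x_v)$ cover $B_\rho$ and the balls $B_{40r_v}(x_v)$ have bounded overlap. Set
\[
\psi_v=(1-|x-x_v|^2/r_v^2)_+^2,\qquad\phi_v=\psi_v\Big/\sum_w\psi_w .
\]
If $r_v\ge\tau$, let $h^v=h$. If $r_v<\tau$, let $h^v$ be given by Lemma \ref{lem:height} in $B_{40r_v}(x_v)$. The numbers $\eta_v=\|\chi_E-\chi_{C(a,h^v)}\|_{x_v,20r_v}$ satisfy
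\begin{equation}\label{eq:sum}
\sum_vr_v^{n-1}\eta_v^2\le K\tau\delta+K_\tau H^2 .
\end{equation}
Define $u_i=a_i\cdot x+\sum_v\phi_vh_i^v$. Let $E'$ assign to each point of $B_\rho$ the least index that maximizes $u_i$, and let $E'=E$ outside $B_\rho$.

\smallskip\noindent\textit{Step 2. (Local estimates).}
Let $\bar\eta_v$ be the largest $\eta_w$ among the balls $B^w$ that meet $B^v$. We claim that
\begin{equation}\label{eq:loc}
\Ex_a(E';B^v)\le Kr_v^{n-1}\bar\eta_v^2,\qquad\|\chi_{E'}-\chi_{C(a,h^v)}\|_{L^1(B^v)}\le Kr_v^n\bar\eta_v .
\end{equation}
The interfaces of $E'$ in $B^v$ lie in boundedly many algebraic hypersurfaces of bounded degree. By Crofton's formula their area is at most $Kr_v^{n-1}$. This proves \eqref{eq:loc} unless $\bar\eta_v$ is small.

If $\bar\eta_v$ is small, apply Lemma \ref{lem:fans} in $B_{4r_v}(x_v)$ to $h^v$ and each neighboring $h^w$. After adding a constant to each $h^w$, we have $|h_i^w-h_i^v|\le Kr_v\bar\eta_v$ for $i\in J$. By (F3), the labels outside $J$ are below the maximum by $cr_v$ on $B^v$, for every $h^w$. So they do not occur in $E'\cap B^v$. For $i,j\in J$ we have on $B^v$
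\[
|u_{ij}-a_{ij}\cdot x-h^v_{ij}|\le Kr_v\bar\eta_v,\qquad|\nabla u_{ij}-a_{ij}|\le K\bar\eta_v .
\]
This gives \eqref{eq:loc}.

\smallskip\noindent\textit{Step 3. (Comparison).}
Let $A_s=\{\rho-s<|x|<\rho\}$. By \eqref{eq:loc}, Lemma \ref{lem:height} and the Cauchy--Schwarz inequality,
\[
\int_{A_s}|\chi_{E'}-\chi_E|\le Ks\,\Ex_a(E;A_{Ks})^{1/2}=o(s)\qquad\text{as }s\to0 .
\]
Test \eqref{eq:exc} with radial cutoffs that pass from $1$ to $0$ across $A_s$. We find that $E'$ has finite perimeter in $B_\rho$. It also has the same inner trace as $E$ on $\partial B_\rho$. Minimality gives $\Ex_a(E;B_\rho)\le\Ex_a(E';B_\rho)+\omega$. Now \eqref{eq:sum} and \eqref{eq:loc} imply \eqref{eq:weakc}.

\smallskip\noindent\textit{Step 4. (Absorption).}
Let $M$ be the supremum of $r^{n+3}\Ex_a(E;B_{r/2}(x))$ over all $B_r(x)\subset B_2$. Cover $B_{r/2}(x)$ by boundedly many balls $B_{r/8}(y)$ centered in it, and apply \eqref{eq:weakc} in each $B_{r/4}(y)$. Since $\|\chi_E-\chi_C\|_{y,r/4}\le Kr^{-n-1}H$, we get $M\le K\tau M+K_\tau H^2+K\omega$. It remains to fix $\tau$ small.
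\end{proof}

\section{The linearized problem}\label{S:lin}

Fix a fan and a ball $B$. A \emph{compatible function} is a family $f=(f_{ij})$ with $f_{ij}=-f_{ji}\in H^1(W_{ij}\cap B)$ and
\begin{equation}\label{eq:comp}
f_{ij}+f_{jl}+f_{li}=0\quad\text{on every edge }W_{ijl}.
\end{equation}
We abbreviate $\sum_{i<j}\sigma_{ij}^{-1}\int_{W_{ij}\cap A}$ by $\int_{W\cap A}$, and gradients are tangential. We call $f$ \emph{harmonic} if $\int_W\nabla f\cdot\nabla g=0$ for every compatible $g$ with compact support in $B$.

A vector field $X$ gives the compatible function $f^X_{ij}=a_{ij}\cdot X$. We call $f^X$ \emph{rigid} if $X=Sx+b$ with $S$ skew-symmetric.

\subsection{Preliminary remarks}

Let $m_{ij}$ be the outer conormal of $W_{ij}$ along $W_{ijl}$. The pairs $(e_{ij},m_{ij})$, $(e_{jl},m_{jl})$, $(e_{li},m_{li})$ are equally oriented orthonormal bases of the plane normal to the edge. A harmonic $f$ satisfies $\Delta f_{ij}=0$ and, on each edge,
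\begin{equation}\label{eq:nat}
\sigma_{ij}^{-1}\partial_mf_{ij}=\sigma_{jl}^{-1}\partial_mf_{jl}=\sigma_{li}^{-1}\partial_mf_{li}=:t .
\end{equation}
Identify the three walls near the edge. The sum in \eqref{eq:comp} extends harmonically by odd reflection. The differences of the functions $f_{ij}/\sigma_{ij}$ extend by even reflection. So $f$ is smooth up to the edges. Rigid functions satisfy \eqref{eq:nat} and are harmonic.

Let $\rho$ be the distance from the set where at least four of the $\ell_i$ are maximal. This set has codimension two in the walls. Let $\zeta_\eps$ be the logarithmic cutoff that vanishes for $\rho\le\eps^2$ and equals $1$ for $\rho\ge\eps$. Hardy's inequality in codimension two shows that $g/(\rho\log\rho)\in L^2(\{\rho<1/2\})$ for $g\in H^1$ with compact support. Hence $\zeta_\eps g\to g$ in $H^1$. A single point can be removed in the same way.

Near an edge, a compatible function is an $H^1$ limit of smooth compatible functions that are constant in the conormal direction close to the edge. These have the form $f^X$. Consequently,
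\begin{equation}\label{eq:dense}
\text{harmonicity need only be tested on }f^X,\ X\in C^\infty_c(B;\R^n).
\end{equation}

Finally, suppose that $n=k\geq2$, that $h=0$, and that $f_{ij}=b_{ij}\cdot x$ is harmonic, with $b_{ij}\perp a_{ij}$. The component of $b_{ij}+b_{jl}+b_{li}$ along the edge vanishes by \eqref{eq:comp}. By \eqref{eq:nat}, its normal component is $t(\sigma_{ij}m_{ij}+\sigma_{jl}m_{jl}+\sigma_{li}m_{li})=0$. So $b_{ij}=Ta_{ij}$ for a linear map $T$ with $a_{ij}\cdot Ta_{ij}=0$. The tensors $a_{ij}\otimes a_{ij}$, $i<j$, form a basis of the symmetric matrices, so $T$ is skew. Thus
\begin{equation}\label{eq:linrig}
\text{a harmonic function that is linear on each wall is rigid.}
\end{equation}

\subsection{Decay of harmonic functions}

If $h=0$, the \emph{link} is the intersection of the walls with $\Sp^{n-1}$. The Dirichlet form on compatible functions on the link has discrete spectrum, by Rellich's theorem. An eigenfunction $g$ with eigenvalue $\mu(\mu+n-3)$, $\mu\geq0$, gives a harmonic function $|x|^\mu g$. Separating variables, a harmonic function in a ball centered at $0$ is an orthogonal sum of such terms. The singular radial solutions are excluded because the energy is finite. The eigenvalue $0$ corresponds to the rigid functions with $S=0$.

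\begin{prop}\label{prop:lin}
\leavevmode
\begin{enumerate}
\item If $h=0$, every homogeneous harmonic function of degree at most $1$ is rigid.
\item There are $\gamma,r_0\in(0,1)$ with the following property. If $f$ is harmonic in $B_1$ on any fan and $r\le r_0$, then for some rigid $f^X$,
\begin{align}
\int_{W\cap B_r}|\nabla f|^2&\le Kr^{n-1}\int_{W\cap B_1}|\nabla f|^2,\label{eq:morrey}\\
\int_{W\cap B_r}\frac{|f-f^X|^2}{r^2}+|\nabla(f-f^X)|^2&\le Kr^{n-1+2\gamma}\int_{W\cap B_1}|\nabla f|^2 .\label{eq:decay}
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$, for all $n$ and all simplicial tensions. The case $k=0$ is empty.

\smallskip\noindent\textit{Step 1. (Reduction of (1) to $n=k$).}
Let $y$ be a coordinate orthogonal to all the $a_i$. By difference quotients, $\partial_yf$ is harmonic, and it is homogeneous of degree at most $0$. The expansion above shows that it is zero or equals $a_{ij}\cdot b$ for some $b$ in the span of the $a_i$. Subtracting a rigid function, we may assume that $f$ is independent of all such coordinates.

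For $k=1$, $f$ is now constant. For $k=2$, it is affine on three rays, and \eqref{eq:linrig} applies. For $n=k\ge3$, we must show that the first nonzero eigenvalue of the link is $n-2$, with rigid eigenfunctions.

\smallskip\noindent\textit{Step 2. (The case $n=k=3$).}
The link consists of six arcs of length less than $\pi$, meeting at four points. Consider $\mathcal Q(g)=\int(g')^2-g^2$. By \eqref{eq:linrig} its kernel consists of rigid functions and has dimension $3$, for every tetrahedron. The eigenvalues depend continuously on $\sigma$, and the simplicial tensions form a connected set. So the index of $\mathcal Q$ does not depend on $\sigma$.

The form $\mathcal Q$ is positive on functions that vanish at the four points. Their $\mathcal Q$-orthogonal complement consists of the solutions of $g''+g=0$, and has dimension $8$ by \eqref{eq:comp}. Take the regular tetrahedron with alternate vertices of the cube $[-1,1]^3$. Let $X=Dx$, with $D$ diagonal and traceless. On each arc, $f^X$ is a multiple of $\sin s$, where $s\in(-s_0,s_0)$ is the arclength from the midpoint. The multiples are proportional to the differences of the entries of $D$. Since $\int_{-s_0}^{s_0}\cos2s\,ds>0$, the form is positive on this two-dimensional space.

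Hence the index is at most $8-3-2=3$. The eigenvalue $0$ already has multiplicity $3$, so there is no eigenvalue in $(0,1)$.

\smallskip\noindent\textit{Step 3. (The case $n=k\geq4$).}
Let $g$ be an eigenfunction with eigenvalue $\lambda>0$ on the link, which has dimension $d=n-2\ge2$. Near each point of the link some chamber is absent. So \eqref{eq:morrey} holds there for $|x|^\mu g$, by induction. It follows that $\int_{\{\rho<s\}}|\nabla g|^2\le K's^2$, and hence that $\int|\nabla\zeta_\eps|^2|\nabla g|^2\to0$.

On each face of the link, $V=\nabla^2g\,\nabla g-\Delta g\,\nabla g$ satisfies
\[
\dv V=|\nabla^2g|^2-(\Delta g)^2+(d-1)|\nabla g|^2 .
\]
The edges are totally geodesic. Denoting derivatives along them by primes, we have $V\cdot m=\nabla'g\cdot\nabla'\partial_mg-\partial_mg\,\Delta'g$. By \eqref{eq:comp} and \eqref{eq:nat}, the three fluxes at an edge, weighted by $\sigma_{ij}^{-1}$, add up to zero.

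Integrate $\zeta_\eps^2\dv V$ and let $\eps\to0$. The Cauchy--Schwarz inequality first gives $\nabla^2g\in L^2$, and then
\[
\int|\nabla^2g|^2=\big(\lambda^2-(d-1)\lambda\big)\int g^2 .
\]
Since $|\nabla^2g|^2\ge\lambda^2g^2/d$, we get $\lambda\ge d$. In case of equality, $\nabla^2g=-g\,\mathrm{Id}$, so $|x|g$ is linear on each wall. By \eqref{eq:linrig} it is rigid. This proves (1).

\smallskip\noindent\textit{Step 4. (Proof of (2)).}
Let $z$ be the point nearest to $0$ at which all the $\ell_i$ agree. The ball $B_{c|z|}$ misses some chamber, so the induction hypothesis applies in it. This suffices if $|z|\ge1/8$.

Otherwise, expand $f$ in $B_{1/2}(z)$. By (1) and discreteness of the spectrum, the terms that are not rigid have degree at least $1+\gamma$, for some $\gamma>0$. This gives both estimates in the balls $B_s(z)$, $s\le1/4$, and hence in $B_r$ when $r$ is at least a fixed multiple of $|z|$. For smaller $r$, apply the induction hypothesis in $B_{c|z|}$ to $f$ and to $f-f^X$, where $f^X$ is the rigid part of the expansion.
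\end{proof}

\begin{cor}\label{cor:poinc}
Let $n=k\ge3$ and $h=0$, and let $\mathsf g$ be the standard Gaussian density. If $f$ is compatible and homogeneous of degree one, then
\[
\inf_{c\in\R^I}\int_W(f_{ij}-c_{ij})^2\,\mathsf g\le\int_W|\nabla f_{ij}|^2\,\mathsf g .
\]
\end{cor}

\begin{proof}
Write $f=|x|(g_0+g_1)$, where $g_0$ is the projection on the zero eigenspace of the link. On the walls, $|x|$ is distributed as the norm of a standard Gaussian vector in $\R^{n-1}$. Its second moment is $n-1$ and its variance is at most $1$. Up to a common factor, the left side is thus at most $\int g_0^2+(n-1)\int g_1^2$. The right side is $\int g_0^2+g_1^2+|\nabla g_1|^2$, and $\int|\nabla g_1|^2\ge(n-2)\int g_1^2$.
\end{proof}

\section{Regularity near standard junctions}\label{S:reg}

Fix $0<\kappa<\min\{\gamma,\beta/2\}$, and set
\[
\mathbf e(x,r)=\min_a\,r^{1-n}\Ex_a(E;B_r(x)),
\]
where the minimum is over all frames.

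\begin{prop}[Decay of the excess]\label{prop:decay}
There are $\vartheta\in(0,1/4)$ and $\delta_0,K_0>0$ such that, if $E$ is $\omega$-minimizing in $B_1$ and $\mathbf e(0,1)\le\delta_0$, then
\[
\mathbf e(0,\vartheta)\le\tfrac12\vartheta^{2\kappa}\,\mathbf e(0,1)+K_0\,\omega .
\]
\end{prop}

\begin{proof}
We fix $\vartheta$ at the end. If the claim fails, there are $\omega_m$-minimizing partitions $E^m$ with $0<\delta_m=\mathbf e(0,1)\to0$ and $\omega_m/\delta_m\to0$, for which $\mathbf e(0,\vartheta)>\frac12\vartheta^{2\kappa}\delta_m$. After rotations, the same frame $a$ is optimal in $B_1$ for all $m$.

\smallskip\noindent\textit{Step 1. (The limit function).}
Let $B=B_{1/2}$. Lemma \ref{lem:height} gives fans $C^m=C(a,h^m)$ at $L^1(B)$ distance at most $K\sqrt{\delta_m}$ from $E^m$. We may take $h^m$ bounded, by adding a constant and raising the entries of chambers far from $B$. Passing to a subsequence, we have $h^m\to h$ and
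\[
(F_m-F_{C^m})/\sqrt{\delta_m}\rightharpoonup\mu
\]
as measures in $B$. Let $C=C(a,h)$ and $A_{ij}=\Hn\llcorner W_{ij}$.

Consider a ball compactly contained in some $C_i\cap B$. By \eqref{eq:perb}, the perimeter of $E^m$ in it is $O(\sqrt{\delta_m})$. By the relative isoperimetric inequality, the other chambers have volume $o(\sqrt{\delta_m})$ in it. So $\mu$ is supported on the closure of the walls.

Let $A^m_{ij}=\Hn\llcorner\Sigma^m_{ij}$. We have $DF_m=\sum a_{ij}\otimes e_{ij}\,A_{ij}^m+O(\sqrt{\delta_m})$, and the tensors $a_{ij}\otimes e_{ij}$ are linearly independent. Hence $A_{ij}^m\rightharpoonup A_{ij}$. By \eqref{eq:exc} we may assume that
\[
\delta_m^{-1/2}(\nu_{ij}-e_{ij})A_{ij}^m\rightharpoonup\tau_{ij}A_{ij},\qquad\sum_{i<j}\sigma_{ij}\int|\tau_{ij}|^2dA_{ij}\le2,\qquad\tau_{ij}\perp e_{ij}.
\]
Since $F_{C^m}$ is a gradient,
\begin{equation}\label{eq:curl}
\curl\mu=\sum_{i<j}(a_{ij}\wedge\tau_{ij})A_{ij},\qquad\text{where }a\wedge\tau=a\otimes\tau-\tau\otimes a .
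\end{equation}

By \eqref{eq:hom}, $\mu$ is the singular part of the derivative of a $BV$ function. It is supported on finitely many hyperplanes, so it is the jump part \cite[Section 3.9]{AFP}. Thus $\mu=\sum_{i<j}f_{ij}e_{ij}A_{ij}$ with $f_{ij}\in L^1$.

Inside a wall, \eqref{eq:curl} says that $\nabla f_{ij}=\sigma_{ij}\tau_{ij}$. Along an edge, the curl of $\mu$ has density $-(f_{ij}+f_{jl}+f_{li})\,e_{ij}\wedge m_{ij}$ with respect to $\mathcal H^{n-2}$, and this must vanish. So $f$ is compatible, and $\int_{W\cap B}|\nabla f|^2\le2$.

\smallskip\noindent\textit{Step 2. (Harmonicity).}
Deform $E^m$ by $x\mapsto x+tX$, with $X\in C_c^\infty(B;\R^n)$. The new excess is the sum of the integrals $\int\sigma_{ij}(|N|-e_{ij}\cdot N)\,dA^m_{ij}$, where
\[
N=\operatorname{cof}(\mathrm{Id}+tDX)\,\nu=\nu+t\big((\dv X)\,\nu-DX^T\nu\big)+O(t^2).
\]
So the excess changes by
\[
-t\sum_{i<j}\int(\nu_{ij}-e_{ij})\cdot\nabla(a_{ij}\cdot X)\,dA^m_{ij}+O(|t|\delta_m+t^2).
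\]
This change is at least $-\omega_m$. Take $t=s\sqrt{\delta_m}$, divide by $\delta_m$, and let $m\to\infty$. We obtain $-s\int_W\nabla f\cdot\nabla f^X+O(s^2)\ge0$ for all $s\in\R$. By \eqref{eq:dense}, $f$ is harmonic in $B$.

\smallskip\noindent\textit{Step 3. (Improvement).}
For small $\vartheta$, \eqref{eq:decay} gives $X=Sx+b$, with $S$ skew, such that
\[
\int_{W\cap B_{2\vartheta}}|f-f^X|\le K\vartheta^{n+\gamma}.
\]
Let $\widehat C^m$ be the preimage of $C^m$ under the isometry $x\mapsto e^{\sqrt{\delta_m}S}x+\sqrt{\delta_m}\,b$. It is a fan, and
\[
\delta_m^{-1/2}\sum_ia_i\big(\chi_{E_i^m}-\chi_{\widehat C_i^m}\big)\rightharpoonup\sum_{i<j}(f_{ij}-f^X_{ij})\,e_{ij}A_{ij}.
\]
The test functions in the weak norm form a relatively compact set for uniform convergence. Therefore
\[
\limsup_{m\to\infty}\delta_m^{-1/2}\|\chi_{E^m}-\chi_{\widehat C^m}\|_{0,2\vartheta}\le K\vartheta^\gamma .
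\]
Lemma \ref{lem:cacc} in $B_{2\vartheta}$ gives $\mathbf e(0,\vartheta)\le(K\vartheta^{2\gamma}+o(1))\delta_m$. The constant $K$ is independent of $\vartheta$. So we reach a contradiction if $\vartheta$ was fixed with $K\vartheta^{2\gamma}<\frac12\vartheta^{2\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Assume first that $n\ge\max\{k,3\}$ and that $C$ is a fan. By Lemma \ref{lem:cacc}, $\mathbf e(0,1)\le K\eps^2$. Iterating Proposition \ref{prop:decay} gives
\begin{equation}\label{eq:camp}
\mathbf e(x,r)\le K\eps^2r^{2\kappa}\qquad\text{for }x\in B_{1/2},\ r\le1/2 .
\end{equation}

\noindent\textit{Step 1. (Fans at all scales).}
For each level $p\ge1$ let $r_p=4^{-p-2}$. Take a maximal $r_p/2$-separated set of points $x_v\in B_{1/2}$. Take a partition of unity $\phi_v$ on $B_{1/2}$, with $\phi_v$ supported in $B_{r_p}(x_v)$ and $|\nabla^s\phi_v|\le Kr_p^{-s}$ for $s\le2$. By \eqref{eq:camp} and Lemma \ref{lem:height}, there are fans $C^v$, defined by functions $\ell^v$, such that
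\[
\|\chi_E-\chi_{C^v}\|_{L^1(B_{8r_p}(x_v))}\le K\eps r_p^{n+\kappa}.
\]
Let $J_v$ be the set of labels whose chamber in $C^v$ meets $B_{3r_p}(x_v)$. At level $0$ we use a single index $w$, with $C^w=C$, $\phi_w=1$ and $J_w=I$.

Suppose that $v$ has level $p+1$, that $w$ has level $p$, and that the supports of $\phi_v$ and $\phi_w$ meet. By (F1), $J_v\subset J_w$. By Lemma \ref{lem:fans},
\begin{equation}\label{eq:vw}
|\ell^v_{ij}-\ell^w_{ij}|\le K\eps r_{p+1}^{1+\kappa}\quad\text{on }B_{4r_{p+1}}(x_v)\qquad\text{for }i,j\in J_v,
\end{equation}
and the chambers of $C^w$ with labels outside $J_v$ miss $B_{2r_{p+1}}(x_v)$.

\smallskip\noindent\textit{Step 2. (The functions $u_i$).}
Choose $i_v\in J_v$ for each $v$. Let $u^0=\ell$, and define
\[
u_i^{p+1}=u_i^p+\sum_{v\text{ of level }p+1,\ i\in J_v}\phi_v\,\big(\ell^v_{ii_v}-u^p_{ii_v}\big).
\]
Call $v$ \emph{active} at $x$ if $\phi_v(x)\ne0$. If $i,j\in J_w$ for all $w$ of level $p$ that are active at $x$, then the definition gives
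\begin{equation}\label{eq:interp}
u^p_{ij}(x)=\sum_{w\text{ of level }p}\phi_w(x)\,\ell^w_{ij}(x).
\end{equation}
Since $J_v\subset J_w$, each term added at level $p+1$ therefore equals $\phi_v\sum_w\phi_w(\ell^v_{ii_v}-\ell^w_{ii_v})$. By \eqref{eq:vw},
\[
|\nabla^s(u^{p+1}-u^p)|\le K\eps r_{p+1}^{1+\kappa-s},\qquad s=0,1,2 .
\]
So $u^p$ converges to a map $u$ with $\|u-\ell\|_{C^{1,\kappa}(B_{1/2})}\le K\eps$.

\smallskip\noindent\textit{Step 3. (Identification of the chambers).}
Let $x$ be a density point of $E_i$, and let $l\ne i$. By (F1), $J_v=\{i\}$ for all active $v$ of high level. Let $p$ be the last level at which $l\in J_w$ for all active $w$. Choose an active $v$ of level $p+1$ with $l\notin J_v$, and a label $j\in J_v$ that maximizes $\ell^v_j(x)$.

For every active $w$ of level $p$, Step 1 and (F3) give $\ell^w_{lj}(x)\le-cr_{p+1}+K\eps r_{p+1}$. By \eqref{eq:interp} the same bound holds for $u^p_{lj}(x)$. The later corrections add at most $K\eps r_{p+1}$. So $u_l(x)<u_j(x)$ if $\eps_0$ is small. This holds, with some $j$, for every $l\ne i$. Hence $i$ is the only label that maximizes $u(x)$, as required.

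\smallskip\noindent\textit{Step 4. (General dimension).}
In general, consider the cylinder $E\times\R^{k+1}$. By slicing, it is a $(K\Lambda,\beta)$-minimizer. Subtract a common affine function from the $\ell_i$, and extend their gradients to a frame in $\R^{n+k+1}$. For $l\notin J$, take $h_l$ so negative that $\ell_l$ stays far below the maximum in $B_3$.

The previous steps apply to the cylinder, and no label outside $J$ maximizes $u$. Restrict $u$ to a generic slice $\R^n\times\{y\}$ close to $y=0$. This gives the required functions, after an inessential adjustment of the radius.

By this representation, a blow-up of $E$ at $x$ is the cone defined by the linear parts of those $u_i$ that are maximal at $x$. Any two of its chambers share a wall. By \eqref{eq:camp}, the cylinder over it has zero excess for some frame $a$. So the vectors $a_{ij}$ of its labels lie in $\R^n$ and are normal to its walls. Hence it is a standard cone.
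\end{proof}

\section{Minimizing cones}\label{S:cones}

\subsection{An inequality for polytopes}

Let $n\in\{2,3\}$, and let $p_1,\dots,p_N$ be the vertices of an $n$-dimensional polytope in $\R^n$. If $n=3$, we assume that its facets are triangles. A pair of vertices that is not an edge is a \emph{diagonal}. For $z\in\R^N$, let $W_{ij}(z)$ be the set where $p_i\cdot x+z_i=p_j\cdot x+z_j$ is the largest of the numbers $p_l\cdot x+z_l$.

The endpoints of a diagonal lie on no common facet. So their normal cones meet only at $0$, and $W_{ij}(z)\subset B_{K|z|}$ for a diagonal. In this section constants may depend on the polytope.

\begin{prop}\label{prop:poly}
Let $q_1,\dots,q_N$ be vertices of a simplex in $\R^k$, with repetitions allowed. Set $d_{ij}=|p_i-p_j|$ and $s_{ij}=|q_i-q_j|$. If $s_{ij}=d_{ij}$ on every edge and $N\ge n+2$, then there is $z\in\R^N$ such that
\[
\sum_{\mathrm{diagonals}}(d_{ij}-s_{ij})\,\Hn(W_{ij}(z))>0 .
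\]
\end{prop}

\begin{proof}
Let $x\in\R^n$, $y\in\R^k$ and $w\in\R^N$ be independent standard Gaussian vectors. For a diagonal, let $\bar A_{ij}$ be the expectation of $\Hn(W_{ij}(z))$ when $z_l=q_l\cdot y$.

\smallskip\noindent\textit{Step 1. (A Gaussian inequality).}
For small $t\ge0$ and $\eps>0$, let
\[
X_i=\sqrt{1-t}\,p_i\cdot x+Z_i,\qquad Z_i=\sqrt t\,q_i\cdot y+\eps w_i,\qquad M(t,h)=\EE\max_i(X_i+h_i).
\]
Conditioning on $Z$ shows that the Hessian of $M$ in $h$ is the quadratic form $L(c)=\sum_{i<j}L_{ij}c_{ij}^2$, where
\begin{equation}\label{eq:L}
L_{ij}(t,h)=d_{ij}^{-1}\,\EE\int_{W_{ij}(Z+h)}\mathsf g_{1-t}\,d\Hn .
\end{equation}
Here $\mathsf g_{1-t}$ is the density of $\sqrt{1-t}\,x$. The covariance of $X$ is affine in $t$. So the heat equation gives
\[
2\,\partial_tM=\sum_{\mathrm{diagonals}}(s_{ij}^2-d_{ij}^2)L_{ij}=:\psi .
\]
We claim that, at $h=0$,
\begin{equation}\label{eq:psi}
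2\,\partial_t\psi\le\sup_{c\in\R^N}\big(2\,c\cdot\nabla_h\psi-L(c)\big).
\end{equation}

Write $X_{ij}=b_{ij}\cdot\xi$, where $\xi$ is standard Gaussian in $\R^{N-1}$. The points $b_i$ are affinely independent because $\eps>0$. Let $T$ be the symmetric matrix with $b_{ij}\cdot Tb_{ij}=s_{ij}^2-d_{ij}^2$. Let $H$ be the distributional Hessian of $\max_ib_i\cdot\xi$. It equals $b_{ij}\otimes b_{ij}/|b_{ij}|$ times surface measure on the wall between $i$ and $j$. The heat equation and two integrations by parts give
\[
2\,\partial_t\psi=\int\big((T:\nabla^2)(T:H)\big)\,\mathsf g=\int\big(H(T\xi,T\xi)-\operatorname{tr}(THT)\big)\,\mathsf g .
\]
Set $f_{ij}=b_{ij}\cdot T\xi$, and use the notation of Section \ref{S:lin} for the fan of the $b_i$. The last integral is at most $\int_W(f_{ij}^2-|\nabla f_{ij}|^2)\,\mathsf g$. If $c_{ij}=b_{ij}\cdot\theta$, one integration by parts gives
\[
\int_Wc_{ij}f_{ij}\,\mathsf g=\int H(\theta,T\xi)\,\mathsf g=c\cdot\nabla_h\psi .
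\]
Moreover, $\int_Wc_{ij}^2\,\mathsf g=L(c)$. Since $N-1\geq3$, Corollary \ref{cor:poinc} now yields \eqref{eq:psi}.

\smallskip\noindent\textit{Step 2. (Small times).}
On the edges of the polytope, $L_{ij}(t,0)$ is bounded below for small $t,\eps$. The edge graph is connected, so $L$ is uniformly positive on vectors with zero sum. The vector $\nabla_h\psi$ has zero sum.

No three of the $p_i$ are collinear. So a displacement of $z$ moves each side of $W_{ij}(z)$ by at most a constant times as much. For a diagonal, the integral in \eqref{eq:L} is therefore Lipschitz on $\{|z|\le R\}$, with constant $K(1+R)R^{n-2}$. It follows that
\[
|\nabla_h\psi(t,0)|\le K(\sqrt t+\eps)^{n-2},\qquad|\psi(0,0)|\le K\eps^{n-1}.
\]
Integrating \eqref{eq:psi} and letting $\eps\to0$, we obtain $\psi(t,0)\le Kt^{n-1}$ when $\eps=0$. Divide by $t^{(n-1)/2}$ and let $t\to0$ in \eqref{eq:L}. This gives
\[
\sum_{\mathrm{diagonals}}\frac{s_{ij}^2-d_{ij}^2}{d_{ij}}\,\bar A_{ij}\le0 .
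\]
Since $2d(d-s)=d^2-s^2+(d-s)^2$, we conclude that
\begin{equation}\label{eq:gain}
\sum_{\mathrm{diagonals}}(d_{ij}-s_{ij})\bar A_{ij}\ge\sum_{\mathrm{diagonals}}\frac{(d_{ij}-s_{ij})^2}{2d_{ij}}\,\bar A_{ij}.
\end{equation}

\smallskip\noindent\textit{Step 3. (Strict inequality).}
It remains to find a pair with $s_{ij}\ne d_{ij}$ and $\bar A_{ij}>0$. Any pair with $s_{ij}\ne d_{ij}$ is a diagonal.

Suppose first that the $q_i$ are distinct. They are affinely independent and the $p_i$ are not, so $s_{ij}\ne d_{ij}$ for some pair. Up to constants, the vectors $(q_l\cdot y)_l$ cover all $z$. The wall $W_{ij}(z)$ has positive area when $z_i,z_j$ are close to $0$ and the other entries are close to $-1$. Hence $\bar A_{ij}>0$.

Suppose instead that a vertex of the simplex is repeated, and let $S$ be the set of its indices. For an open set of $y$, the numbers $z_l=q_l\cdot y$ are maximal exactly for $l\in S$. Near $x=0$ we then see the normal fan of $\{p_l:l\in S\}$, which has a wall $W_{ij}(z)$ of positive area. For this pair, $s_{ij}=0\ne d_{ij}$ and $\bar A_{ij}>0$.

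In both cases \eqref{eq:gain} is strictly positive, and some value of $y$ gives the required $z$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
We treat $n=2$ first, and then $n=3$. Let $E$ be a minimizing cone.

\smallskip\noindent\textit{Step 1. (The polytope of the cone).}
If $n=2$, the interfaces are finitely many rays. Stationarity gives $\sum\sigma\nu=0$, where the normals are oriented cyclically.

If $n=3$, the planar case and Appendix \ref{app} show that every blow-up at a point $x\ne0$ is a standard cone with at most three chambers. By Theorem \ref{thm:eps} and stationarity, the interfaces meet $\Sp^2$ in finitely many great circles or arcs of them. The arcs meet in threes, with $\sum\sigma\nu=0$ at each meeting point.

In both cases, there is a piecewise constant vector field that jumps by $\sigma_{ij}\nu_{ij}$ across each interface. Its derivative $\sum\sigma\,\nu\otimes\nu\,\Hn\llcorner\Sigma$ is symmetric and nonnegative. So it is the gradient of $\max_ip_i\cdot x$, where $p_1,\dots,p_N$ are the vertices of a convex polytope.

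The interfaces of $E$ are the walls of the normal fan of this polytope. The normal cone of $p_i$ lies in a single chamber $E_{\lambda(i)}$, and we set $q_i=a_{\lambda(i)}$. By construction, $s_{ij}=d_{ij}$ on every edge. If $n=3$, every two-dimensional face is a triangle.

If the polytope is a simplex, then $E$ is a standard cone. Otherwise it has dimension $n$ and at least $n+2$ vertices. We show that this is impossible.

\smallskip\noindent\textit{Step 2. (Opening the vertex).}
Take $z$ from Proposition \ref{prop:poly}, and let $G>0$ be the sum appearing there. For large $R$, choose a smooth cutoff $\zeta$ that equals $1$ on $B_R$, vanishes outside $B_{R^2}$, and satisfies $|\nabla\zeta|\le2/(|x|\log R)$. Partition $\R^n$ into $N$ sets according to the largest of the functions $p_i\cdot x+\zeta(x)z_i$.

First give this partition the tensions $d_{ij}$. The identity \eqref{eq:exc}, with $p_i$ in place of $a_i$, shows that its perimeter exceeds that of $E$ by its excess. Its normals differ from the calibrated ones by at most $K|\nabla\zeta|$, and its interfaces have area at most $Kr^{n-1}$ in $B_r$. Since $n\le3$, the excess is at most $K/\log R$.

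Now give the $i$-th set the label $\lambda(i)$. This changes the tensions from $d_{ij}$ to $s_{ij}$, and affects only the diagonals. Their interfaces lie in $B_R$ and coincide with $W_{ij}(z)$. So the perimeter drops by $G$. For large $R$ we have $K/\log R<G$, which contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the set of points at which no blow-up is a standard cone. By Theorem \ref{thm:eps}, $Z$ is closed. The same theorem shows that limits of points of $Z$ remain singular under blow-up, and under convergence of minimizers. By Theorem \ref{thm:cones}, minimizing cones in dimension at most three have no singular points. Federer's dimension reduction (Appendix \ref{app}) gives (1).

Let $x\notin Z$. Translate $x$ to the origin and rescale, so that Theorem \ref{thm:eps} applies with $C$ a blow-up at $0$. All chambers of $C$ meet at $0$ in $E$, so $u_{ij}(0)=0$. By affine independence, there is a unique $\psi$, with values in the span of the $\nabla\ell_{ij}$, such that $\nabla\ell_{ij}\cdot\psi=u_{ij}-\ell_{ij}$.

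The map $\Phi_0=\mathrm{id}+\psi$ is a $C^{1,\kappa}$ diffeomorphism with $\ell_{ij}\circ\Phi_0=u_{ij}$. Then $\Phi=D\Phi_0(0)^{-1}\Phi_0$ maps $E$ to its blow-up at $0$, which is a standard cone. This proves (2).
\end{proof}

\appendix
\section{Blow-ups and volume constraints}\label{app}

We recall the standard facts on blow-ups used above. See \cite{Whi,Leo} for partitions with unequal tensions, and \cite[Chapters 21 and 28]{Mag} for the arguments.

Let $E$ be a $(\Lambda,\beta)$-minimizer and $p(r)=P_\sigma(E;B_r(x))$. Filling a ball with one chamber gives $p(r)\le Kr^{n-1}+\Lambda r^{n-1+\beta}$. The triangle inequality for $\sigma$ makes $P_\sigma$ lower semicontinuous. Pasting competitors along spheres then shows that sequences of $(\Lambda_m,\beta)$-minimizers with $\Lambda_m\to0$ subconverge to minimizers, together with their perimeter measures.

Comparison with cones gives $(n-1)p(r)\le rp'(r)+K\Lambda r^{n-1+\beta}$. Hence $r^{1-n}p(r)$ has a limit as $r\to0$. By the monotonicity formula for minimizers, every blow-up is a minimizing cone. A blow-up of a minimizing cone at $x\ne0$ is a cylinder over a minimizing cone in $\R^{n-1}$. These facts, with the persistence of singular points under limits, are all that Federer's dimension reduction uses.

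\begin{proof}[Proof of Corollary \ref{cor:grushin}]
The map $\Psi$ transforms $P_\alpha$ into the Euclidean perimeter. It transforms Lebesgue measure into the measure with density $|(\alpha+1)x|^{-\alpha/(\alpha+1)}$. This is \cite[Proposition 2.3]{MM} for $n=2$, and the change of variables is the same for every $n$. A ball of radius $r$ has weighted volume at most $Kr^{n-1+\beta}$, where $\beta=1/(\alpha+1)$.

Join two labels if their interface has positive area outside $\{x=0\}$. This graph is connected, because a set of finite positive volume cannot have all its boundary in a hyperplane. Along a spanning tree, choose $k$ vector fields, supported in small balls away from $\{x=0\}$, whose first variations of the $k$ volumes are independent. Choose a second such family, with supports at positive distance from those of the first.

Every sufficiently small ball $B_r$ misses one of the two families. As in Almgren's volume-fixing lemma \cite[Chapter 29]{Mag}, the flows of that family restore the volumes after any change in $B_r$, at a cost of at most $\Lambda r^{n-1+\beta}$. So $\Psi(E)$ is locally a $(\Lambda,\beta)$-minimizer, and Theorem \ref{thm:main} applies.
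\end{proof}

\end{document}
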